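\documentclass[11pt]{article}
\usepackage{fullpage,amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\opt}{\mathsf{opt}}
\newcommand{\algo}{\mathsf{algo}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\E}{\mathbb{E}}

\title{Online Load Balancing between Related and Unrelated Machines}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In online load balancing, each job must be placed on one of $m$ machines when it arrives, and the goal is to minimize an $\ell_q$-norm of the loads. The optimal competitive ratio is constant for related machines (Aspnes \emph{et al.}, JACM 1997; Im \emph{et al.}, STOC 2018) and $\Theta(\min\{q,\log m\})$ for unrelated machines. We identify a parameter that governs the ratio between these extremes.
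\begin{itemize}
\item \emph{A characterization.} A machine model is the set of speed vectors that jobs may have. We consider \emph{closed} models, in which, roughly, a job may combine two implementations and may refuse machines that are too slow for it. For \emph{every} closed model and every $q$, the optimal ratio is $\Theta(\min\{q,\log W\})$, where $W$ is a static quantity that we call the \emph{width} of the model. The algorithm is deterministic, and the lower bound holds for randomized algorithms that may split jobs. Related and unrelated machines are the cases $W=4$ and $W=4m$.
\item \emph{New tight bounds.} If all jobs merely agree on the ranking of the machines, the optimal makespan ratio is $\Theta(\log\log m)$. The same bound is tight for single-crossing speeds and for server hierarchies with speeds. For vector scheduling with heterogeneous speeds, the ratio is $\Theta(\log\log m)$ in two dimensions and $\Theta(\log m)$ already in three.
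\end{itemize}
Our main tool is the \emph{core} of a model, which takes over the role that machine smoothing plays for related machines. We also give a black-box reduction from $\ell_q$-norms to makespan for related machines with arbitrary eligibility constraints.
\end{abstract}

\section{Introduction}

Since the work of Graham~\cite{Graham}, online load balancing has been studied one machine model at a time. On \emph{related} machines, a machine has the same speed for all jobs, and a constant competitive ratio is possible for the makespan~\cite{AAFPW,BCK}. Im, Kell, Panigrahi, and Shadloo~\cite{IKPS} extended this to all $\ell_q$-norms. On \emph{unrelated} machines, speeds depend arbitrarily on the job, and the optimal ratio is $\Theta(\min\{q,\log m\})$~\cite{ANR,AAFPW,AAGKKV}.

Many systems fit neither description. A newer server may be faster than an older one on every job, but by a factor that depends on the job. Machines may come in a few types. They may also have a few resources with separate speeds, which is the \emph{heterogeneous} vector scheduling problem of~\cite{IKPS}. That paper proves an $\Omega(\log m)$ lower bound with $\Theta(\log m)$ resources, and leaves open the case of a fixed number of resources. Algorithms for related machines do not apply to such systems, and algorithms for unrelated machines ignore their structure. This raises a general question: \emph{which property of a machine model determines its competitive ratio?}

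\smallskip
We answer this question for all models that satisfy natural closure conditions. The answer is the \emph{width}. Informally, this is the largest number of comparable job types that can be given disjoint sets of machines, with each type keeping a constant fraction of the processing power that the entire system offers it. The optimal ratio is obtained by substituting the width for $m$ in the bound for unrelated machines. In particular, a family of closed models has bounded makespan ratio if and only if it has bounded width. Moreover, in no closed model does randomization help by more than a constant factor.

\smallskip
The main difficulty is in the upper bound. Small width yields a \emph{core}: a small amount of processing power that accounts for most of what any single job can use. It is tempting to discard everything outside the core. This fails, because machines that are negligible for every single job may together carry almost all of the optimal schedule. Our algorithms therefore apply the core property to a job that need never arrive. We merge all the jobs that are causing trouble into one fictitious job, which can run wherever any of them can. This job belongs to the model, so most of its processing power lies in the core. That bounds what the optimal schedule can do with all the troublesome jobs together.

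\medskip\noindent
{\bf Preliminaries and Results:}
A \emph{profile} is a vector $v\in\mathbb{R}_{\ge0}^m$ of speeds. A \emph{machine model} is a set $\cV$ of profiles, not all zero, that is known to the algorithm. Job $j$ arrives with a size $p_j>0$ and a nonzero profile $v_j\in\cV$, and must be assigned irrevocably to one machine. On machine $i$ it adds load $p_{ij}=p_j/v_j(i)$; speed zero means that the machine is not eligible. The objective is $\|\Lambda\|_q$, where $\Lambda$ is the load vector, and $\opt$ is its offline minimum.

For every $q\geq 1$, the greedy algorithm is $O(q)$-competitive on unrelated machines~\cite{AAGKKV}. So the ratio is constant for $q<2$, and we assume $q\in[2,\infty]$. Let $\gamma=q/(q-1)$, with $\gamma=1$ and $1/q=0$ for the makespan. Following~\cite{IKPS}, the \emph{power} of a profile is
\[
P(v)=\sum_i v(i)^\gamma=\|v\|_\gamma^\gamma .
\]

The \emph{join} $v\vee v'$ is the coordinatewise maximum. It describes a job with two implementations that uses the faster one on each machine. A \emph{truncation} of $v$ sets all entries below some threshold to zero. It describes a job that refuses machines that are too slow for it.

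\begin{definition}
A model is \emph{closed} if it is closed under joins and truncations, and is of one of the following types.
\begin{itemize}
\setlength{\itemsep}{0pt}
\item {\bf Related type:} there are speeds $s_i>0$ such that $v(i)\in\{0,s_i\}$ for all $v\in\cV$ and all $i$.
\item {\bf Unrelated type:} $\cV$ is closed under multiplication by positive scalars.
\end{itemize}
\end{definition}

\begin{definition}
The \emph{width} $W$ of $\cV$ (for the given $q$) is the largest $N$ for which there are nonzero profiles $v_1,\dots,v_N\in\cV$, not necessarily distinct, with
\[
P(v_1\vee\dots\vee v_N)\ \ge\ \frac N4\cdot\max_r P(v_r).
\]
\end{definition}

We always have $4\le W\le 4m$. Every union-closed family of eligible sets on identical machines gives a closed model of related type. So do related machines, if we take all truncations of the speed vector. These form a chain, so $W=4$. Closed models of unrelated type include unrelated machines ($W=4m$), unrelated machines of $k$ types ($W=4k$), and every model defined by constraints of the form ``machine $i$ is never slower than machine $i'$.''

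Our main result is the following. All hidden constants are absolute.

\begin{theorem}\label{thm:main}
For online $\ell_q$-norm load balancing in any closed model of width $W$:
\begin{enumerate}
\setlength{\itemsep}{0pt}
\item (Sections~\ref{sec:makespan}--\ref{sec:unrelated}) There is a deterministic $O(\min\{q,\log W\})$-competitive algorithm.
\item (Section~\ref{sec:lower}) Every algorithm has ratio $\Omega(\min\{q,\log W\})$, even if it is randomized and may split jobs.
\end{enumerate}
\end{theorem}

For splittable jobs, closure under truncations is not needed (Appendix~\ref{app:split}). For unsplittable jobs, none of the three conditions in the definition of a closed model can be dropped (Appendix~\ref{app:examples}). The algorithms are efficient once the cores are known. The cores depend only on $\cV$ and $q$, but we do not claim that they can be found efficiently in general.

One step of the proof needs no closure condition. It shows that the constant ratio of~\cite{IKPS} for scalar jobs follows in a black-box manner from the makespan algorithms that preceded it.

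\begin{theorem}[Section~\ref{sec:reduction}]\label{thm:reduction}
Fix machine speeds $s_i$ and an arbitrary family of eligible sets. A deterministic $\rho$-competitive algorithm for the makespan with speeds $s_i^\gamma$ yields a deterministic $32\rho$-competitive algorithm for the $\ell_q$-norm with speeds $s_i$.
\end{theorem}

Finally, we settle several concrete models, some of which are not closed. Machines are \emph{ordered} if $p_{1j}\le\dots\le p_{mj}$ for every job $j$. A model is \emph{single-crossing} if it consists of positive profiles $v_\theta$, indexed by a linearly ordered set, such that $v_\theta(i)/v_\theta(i')$ is monotone in $\theta$ for all $i,i'$. In a \emph{hierarchy with speeds}, the machines are related and listed in an arbitrary order, and each job is eligible on a prefix of the list. In \emph{heterogeneous vector scheduling}, job $j$ adds load $p_j(k)/s_i(k)$ to machine $i$ in dimension $k\le d$, where the speeds $s_i(k)>0$ are known, and the objective is $\max_k\|\Lambda(k)\|_q$.

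\begin{theorem}[Sections~\ref{sec:apps} and~\ref{sec:lower}]\label{thm:apps}
In the worst case over systems of $m$ machines, the optimal competitive ratio, deterministic or randomized, is:
\begin{enumerate}
\setlength{\itemsep}{0pt}
\item $\Theta(\min\{q,\log\log m\})$ for ordered machines, for single-crossing models, and for hierarchies with speeds;
\item $\Theta(\min\{q,\log\log m\})$ for heterogeneous vector scheduling with $d=2$;
\item $\Theta(\min\{q,\log m\})$ for heterogeneous vector scheduling with any fixed $d\ge3$.
\end{enumerate}
\end{theorem}

For the problems in the first two items, we know of no earlier upper bound asymptotically better than the one for unrelated machines, and of no superconstant lower bound.

\medskip\noindent
{\bf Related Work.}
For the makespan on related machines, Chen and Xiao~\cite{CX} recently improved the deterministic ratio of~\cite{BCK} to $4.858$. Bar-Noy, Freund, and Naor~\cite{BFN} gave constant ratios for linear and tree hierarchies of machines with equal speeds; see~\cite{LLP} for a survey of eligibility constraints. Ordered machines were studied offline in~\cite{HKT}, and processing times of low rank in~\cite{BKTW,MJ}. Tight bounds for vector scheduling on identical and unrelated machines appear in~\cite{IKKP}.

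A complementary line of work fixes the machine model and generalizes the norm. Chen, Im, and Sirri~\cite{CIS} obtain $O(\log m)$ for all symmetric norms on unrelated machines. For related machines they obtain $O(\sqrt{\log m})$ and a superconstant lower bound. Kesselheim, Molinaro, Patton, and Singla~\cite{KMPS} bound fractional ratios through martingales of dual vectors.

We build on several known ideas. The exponential potential and slowest-fit come from~\cite{AAFPW}, and the halving adversary from~\cite{ANR,AAGKKV}. We take from~\cite{IKPS} the use of groups of geometrically increasing power, and the separate treatment of the job-dependent cost $\sum p_{ij}^q$. The quantity in Lemma~\ref{lem:certificate} is the Shtarkov sum from universal coding~\cite{Shtarkov}. Our lower bounds for Theorem~\ref{thm:apps} use indivisibility to keep jobs off large groups of slow machines, as in~\cite{CIS}, and encode eligibility in extra dimensions, as in~\cite{MJ}.

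\medskip\noindent
{\bf Roadmap.}
Section~\ref{sec:cores} introduces cores. Sections~\ref{sec:makespan} and~\ref{sec:reduction} treat models of related type, and Section~\ref{sec:unrelated} treats models of unrelated type. Section~\ref{sec:apps} derives the algorithms of Theorem~\ref{thm:apps}. All lower bounds are in Section~\ref{sec:lower}.

\section{Machine Cores}\label{sec:cores}

Our algorithms use the width only through the next lemma. We call the profile $u$ that it provides a \emph{core at scale $M$}.

\begin{lemma}\label{lem:core}
Let $\cV$ be closed under joins and have width $W$. For every $M>0$ there is $u\in\cV\cup\{0\}$ with $P(u)\le WM$ such that every $v\in\cV$ with $P(v)\le M$ satisfies
\[
\sum_i\big(v(i)^\gamma-u(i)^\gamma\big)^+\le M/4 .
\]
\end{lemma}
\begin{proof}
The left side equals $P(u\vee v)-P(u)$. Start with $u=0$. While some $v$ violates the inequality, replace $u$ by $u\vee v$. After $N$ steps, $u$ is the join of $N$ profiles of power at most $M$, and $NM/4\le P(u)\le NM$. Hence the process stops with $N\le W$.
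\end{proof}

To bound the width in examples, we use a pointwise certificate.

\begin{lemma}\label{lem:certificate}
Let $\cU$ be a model and $\pi\in\mathbb{R}_{\ge0}^m$. Suppose that every truncation $v$ of a profile in $\cU$ satisfies
\begin{equation}\label{eq:pointwise}
v(i)^\gamma\le\pi_i\,P(v)\qquad\text{for all } i.
\end{equation}
Then $\cU$ is contained in a closed model of unrelated type whose width is at most $4\sum_i\pi_i$.
\end{lemma}
\begin{proof}
Take all finite joins of positive multiples of truncations of profiles in $\cU$. This model is closed, because truncation distributes over joins. Inequality~\eqref{eq:pointwise} is invariant under scaling. If $v_1,\dots,v_N$ satisfy it, their join $z$ has $z(i)^\gamma\le\pi_i\max_rP(v_r)\le\pi_iP(z)$. So~\eqref{eq:pointwise} holds throughout the model. Summing the first of these inequalities over $i$ gives the bound on the width.
\end{proof}

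\section{Models of Related Type: Minimizing Makespan}\label{sec:makespan}

In this section and the next, machine $i$ has speed $s_i$ and job $j$ has an eligible set $S_j$. Put $\sigma_i=s_i^\gamma$ and $\sigma(S)=\sum_{i\in S}\sigma_i$. We identify a profile with its support $S$. Its power is then $\sigma(S)$, and joins are unions.

We first solve the makespan problem with speeds $\sigma_i$ and a known target $\lambda$. Let
\[
E_\lambda(j)=\{i\in S_j: p_j\le\lambda\sigma_i\}.
\]
A set of jobs is \emph{$\lambda$-feasible} if each job $j$ can be spread fractionally over $E_\lambda(j)$ so that every machine $i$ receives total size at most $\lambda\sigma_i$. A \emph{$c$-packer} is an online algorithm that, given $\lambda$ and a $\lambda$-feasible sequence, assigns every job $j$ to a single machine in $S_j$ so that every machine $i$ receives total size at most $c\lambda\sigma_i$.

\begin{lemma}\label{lem:packer}
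A closed model of related type has a $9h$-packer, where $h=\lceil\log_2W\rceil+4$.
\end{lemma}

\paragraph{Algorithm.}
Scale the sizes so that $\lambda=1$. For each integer $t$, let $C_t$ be a core at scale $2^t$. Thus $\sigma(C_t)\le W2^t$, and every $S\in\cV$ with $\sigma(S)\le2^t$ has $\sigma(S\setminus C_t)\le2^t/4$. Define the groups
\[
G_t=C_t\setminus\bigcup_{t'\le t-h}C_{t'} .
\]
Fix $T$ with $2^T\ge\sum_i\sigma_i$. Each job $j$ visits the stages $t=T,T-1,\dots$ in turn. In stage $t$ it is assigned to any machine $i\in E_1(j)\cap G_t$ that has so far received total size less than $8\sigma_i$ in that stage. If there is no such machine, it moves on to stage $t-1$.

\paragraph{Analysis.}
The cores are empty for sufficiently small $t$. If $t_0$ is the least index with $i\in C_{t_0}$, then $i$ can lie in $G_t$ only for $t_0\le t<t_0+h$. In each of these stages it receives size at most $9\sigma_i$. It remains to show that every job is assigned.

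Let $U_t$ be the union of the sets $E_1(j)$ over all jobs that reach stage $t$. Each $E_1(j)$ is a truncation of $S_j$, so $U_t\in\cV$. We claim that $\sigma(U_t)\le2^t$ for all $t\le T$.

This holds for $t=T$. Suppose that it holds for $t$. By feasibility, the jobs that reach stage $t$ have total size at most $2^t$. So the set $F$ of machines that end up with size at least $8\sigma_i$ in stage $t$ has $\sigma(F)\le2^t/8$. By the assignment rule, $U_{t-1}\cap G_t\subseteq F$. We also have
\[
\sigma(C_t\setminus G_t)\le\sum_{t'\le t-h}W2^{t'}\le2^t/8 .
\]
Since $U_{t-1}\subseteq U_t$, the core property at scale $2^t$ applies to $U_{t-1}$. Therefore
\[
\sigma(U_{t-1})\le\sigma(U_{t-1}\setminus C_t)+\sigma(C_t\setminus G_t)+\sigma(F)\le 2^t\Big(\frac14+\frac18+\frac18\Big)=2^{t-1},
\]
which proves the claim. Thus $U_t$ is empty once $2^t<\min_i\sigma_i$. Every $E_1(j)$ is nonempty by feasibility, so no job reaches such a stage. This proves Lemma~\ref{lem:packer}.

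\section{Models of Related Type: Minimizing $q$-norms}\label{sec:reduction}

As observed in~\cite{IKPS}, the optimal $q$-norm does not tell us how much load each machine should take. We get around this by running a packer for every target at once, and sending each job to the smallest target that can accept it.

\begin{lemma}\label{lem:reduction}
For any family of eligible sets, a $c$-packer yields a $16c$-competitive algorithm for the $q$-norm.
\end{lemma}

\paragraph{Algorithm.}
For each \emph{level} $\lambda\in\{2^t:t\in\mathbb{Z}\}$, keep a set $J_\lambda$ of jobs, initially empty, and a separate copy of the packer with target $\lambda$. When job $j$ arrives, find the least $\lambda$ for which $J_\lambda\cup\{j\}$ is $\lambda$-feasible. Add $j$ to $J_\lambda$, and let that copy assign it. This level exists: for small $\lambda$ the set $E_\lambda(j)$ is empty, and for large $\lambda$ the set $J_\lambda$ is empty and $\{j\}$ is $\lambda$-feasible.

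\paragraph{Analysis.}
If the highest level of a job on machine $i$ is $2\lambda$, then $i$ receives total size at most $4c\lambda\sigma_i$. Since $\sigma_i/s_i=\sigma_i^{1/q}$, this gives
\begin{equation}\label{eq:level}
\Lambda_i\le4c\lambda\,\sigma_i^{1/q}.
\end{equation}
For $q=\infty$ we are done, because the presence of a job of level $2\lambda$ implies $\opt>\lambda$. So let $q<\infty$. From now on, $J_\lambda$ denotes the final set.

\begin{lemma}\label{lem:cut}
For every level $\lambda$ there are a job set $K_\lambda$, with $J_{2\lambda}\subseteq K_\lambda\subseteq J_\lambda\cup J_{2\lambda}$, and a machine set $U_\lambda$, such that $E_\lambda(j)\subseteq U_\lambda$ for all $j\in K_\lambda$ and the total size $V_\lambda$ of $K_\lambda$ is at least $\lambda\sigma(U_\lambda)$.
\end{lemma}
\begin{proof}
Form a network with arcs of capacity $p_j$ from the source to each $j\in J_\lambda\cup J_{2\lambda}$, infinite arcs from $j$ to $E_\lambda(j)$, and arcs of capacity $\lambda\sigma_i$ from each machine $i$ to the sink. Take a flow that routes all of $J_\lambda$ and augment it to a maximum flow, which still routes all of $J_\lambda$. No job $j\in J_{2\lambda}$ is fully routed, since otherwise $j$ would have been feasible at level $\lambda$ when it arrived.

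Let $K_\lambda$ and $U_\lambda$ be the jobs and machines reachable from the source in the residual network. Then $K_\lambda\supseteq J_{2\lambda}$, and $E_\lambda(j)\subseteq U_\lambda$ for $j\in K_\lambda$. Every machine in $U_\lambda$ is saturated, and all of its flow comes from $K_\lambda$.
\end{proof}

We first bound the cost of the algorithm. A machine $i$ that receives a job $j\in J_{2\lambda}$ either lies in $U_\lambda$ or has $\sigma_i<p_j/\lambda$. So these machines have total power at most $\sigma(U_\lambda)+V_\lambda/\lambda\le2V_\lambda/\lambda$. By~\eqref{eq:level},
\begin{equation}\label{eq:algcost}
\|\Lambda\|_q^q\le2(4c)^q\sum_\lambda V_\lambda\lambda^{q-1}.
\end{equation}

Next, let $\Lambda^{\lambda}$ be the load that the jobs of $K_\lambda$ create in an optimal schedule. We claim that $\|\Lambda^{\lambda}\|_q^q\ge2^{-q}V_\lambda\lambda^{q-1}$. We may assume $V_\lambda>0$. If size at least $V_\lambda/2$ is placed on $U_\lambda$, the claim follows from H\"older's inequality:
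\[
V_\lambda/2\le\sum_{i\in U_\lambda}s_i\Lambda_i^{\lambda}\le\sigma(U_\lambda)^{1/\gamma}\|\Lambda^{\lambda}\|_q\le(V_\lambda/\lambda)^{1/\gamma}\|\Lambda^{\lambda}\|_q .
\]
Otherwise, size at least $V_\lambda/2$ is placed outside $U_\lambda$. A job $j\in K_\lambda$ on a machine $i\notin U_\lambda$ has $p_j>\lambda\sigma_i$. Hence $p_{ij}^q=p_j(p_j/\sigma_i)^{q-1}\ge p_j\lambda^{q-1}$, and the claim follows by summing over these jobs.

The sets $K_{2^t}$ with $t$ even are disjoint, and so are those with $t$ odd. As $x\mapsto x^q$ is superadditive, $\sum_\lambda\|\Lambda^{\lambda}\|_q^q\le2\,\opt^q$. With~\eqref{eq:algcost}, this gives $\|\Lambda\|_q^q\le4(8c)^q\opt^q$. Since $q\geq 2$, Lemma~\ref{lem:reduction} follows.

\smallskip
Lemmas~\ref{lem:packer} and~\ref{lem:reduction}, together with the $O(q)$ bound for greedy, prove the upper bound of Theorem~\ref{thm:main} for models of related type.

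To prove Theorem~\ref{thm:reduction}, recall the rounding theorem of Lenstra, Shmoys, and Tardos~\cite{LST}: a fractional schedule of makespan $\lambda$ that uses only processing times at most $\lambda$ can be rounded to an integral one of makespan at most $2\lambda$. So a $\lambda$-feasible sequence has optimal makespan at most $2\lambda$ for the speeds $\sigma_i$, and a $\rho$-competitive algorithm for these speeds is a $2\rho$-packer. Now apply Lemma~\ref{lem:reduction}.

\section{Models of Unrelated Type: Minimizing $q$-norms}\label{sec:unrelated}

Here a single core serves all scales. Let $u$ be a core at scale $1$, and put $\pi_i=u(i)^\gamma+1/m$ and $\Pi=\sum_i\pi_i$. Then $1\le\Pi\le W+1$.

\begin{lemma}\label{lem:delete}
If $\sum_{i\in Z}\pi_i\le1/4$, then $\sum_{i\notin Z}v(i)^\gamma\ge P(v)/2$ for every $v\in\cV$.
\end{lemma}
\begin{proof}
By scaling, assume $P(v)=1$. Then $\sum_{i\in Z}v(i)^\gamma\le\sum_{i\in Z}\pi_i+\sum_i(v(i)^\gamma-\pi_i)^+\le1/2$.
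\end{proof}

Let $H=\ln(12\Pi)$. If $q<H$, we use the greedy algorithm. So assume $q\ge H$. We give a procedure that may declare failure, that keeps its cost at $O(H)$, and that never fails when $\opt\le1$.

This suffices by doubling. Start with the optimal cost of the first job as a guess, and scale the guess to $1$. On failure, double the guess and start a fresh copy of the procedure from the current job. The guess never exceeds $2\,\opt$, so the total cost is $O(H)\cdot\opt$.

\paragraph{Algorithm.}
For each machine, define a unit of load $w_i$, a height $x_i$, and a price $y_i$:
\[
w_i=34\,\pi_i^{1/q},\qquad x_i=\min\{H,\Lambda_i/w_i\},\qquad y_i=\pi_i^{1/\gamma}e^{x_i}.
\]
A machine is \emph{open} if $x_i<H$. The \emph{charge} of an arriving job $j$ is
\[
\phi_j=\min_{i\text{ open}}\ \max\big\{y_ip_{ij}/17,\ p_{ij}^q\big\}.
\]
For $q=\infty$, read $p^q$ as $0$ if $p\le1$ and as $\infty$ otherwise. If the sum of all charges, including $\phi_j$, exceeds $2\Pi$, declare failure. Otherwise, assign $j$ to a machine that attains the minimum.

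\paragraph{Analysis.}
The cost bound is immediate. Before its last job, machine $i$ has load less than $Hw_i$, and $\|w\|_q=34\,\Pi^{1/q}\le34e$. The vector of the last jobs' loads has $q$-norm at most $(2\Pi)^{1/q}\le e$, by the bound on the charges. Hence $\|\Lambda\|_q\le e(34H+1)$.

\begin{lemma}\label{lem:potential}
At all times, the set $Z$ of machines that are not open has $\sum_{i\in Z}\pi_i\le1/4$, and $\|y\|_\gamma\le3e\Pi$.
\end{lemma}
\begin{proof}
Let $\Phi=\sum_i\pi_ie^{x_i}$, which is initially $\Pi$. We show that assigning $j$ to $i$ raises $\Phi$ by at most $\phi_j$. If $p_{ij}\le w_i$, the increase is at most $2\pi_ie^{x_i}p_{ij}/w_i=y_ip_{ij}/17$. If $p_{ij}>w_i$, which can happen only for finite $q$, the increase is at most $\pi_ie^H\le(p_{ij}/34)^qe^q\le p_{ij}^q$.

Therefore $\Phi\le3\Pi$, and $\sum_{i\in Z}\pi_i\le3\Pi e^{-H}=1/4$. Also, $\|y\|_\gamma^\gamma=\sum_i\pi_ie^{\gamma x_i}\le e^{(\gamma-1)H}\Phi$. Hence $\|y\|_\gamma\le e^{H/q}\Phi^{1/\gamma}\le3e\Pi$.
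\end{proof}

The usual analysis would now compare each charge with the price of the machine used by the optimum. That machine may not be open, and this may be so for almost all jobs. We compare through a join of the jobs instead.

\begin{lemma}\label{lem:nofail}
If $\opt\le1$, the procedure does not fail.
\end{lemma}
\begin{proof}
Suppose that jobs $1,\dots,n-1$ have been assigned, and let $y$ and $Z$ refer to the moment when job $n$ arrives. We show that $\sum_{j\le n}\phi_j\le2\Pi$.

Let the optimum put job $j$ on machine $i_j$, where it has load $p_j^*$, and let $\Lambda^*$ be the optimal load vector. Define $\bar v_j(i)=1/p_{ij}$ if $p_{ij}\le p_j^*$, and $\bar v_j(i)=0$ otherwise. This is a multiple of a nonzero truncation of $v_j$, so it lies in $\cV$. By Lemmas~\ref{lem:delete} and~\ref{lem:potential}, its support is not contained in $Z$. Prices only rise and machines never reopen. Hence $\phi_j$ is finite, and
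\begin{equation}\label{eq:charge}
\phi_j\le\max\big\{y_ip_{ij}/17,\ (p_j^*)^q\big\}\qquad\text{for all $i\notin Z$ with $\bar v_j(i)>0$}.
\end{equation}

Call $j\le n$ \emph{cheap} if $\phi_j\le(p_j^*)^q$, and \emph{expensive} otherwise. As $\opt\le1$, the cheap jobs have total charge at most $1$. If there are expensive jobs, let
\[
z=\bigvee_{j\text{ expensive}}\phi_j\bar v_j\ \in\ \cV .
\]
By~\eqref{eq:charge}, $z(i)\le y_i/17$ for every $i\notin Z$. Applying Lemma~\ref{lem:delete} to $z$ controls the coordinates in $Z$ as well:
\[
\|z\|_\gamma\le\frac2{17}\|y\|_\gamma\le\frac{6e}{17}\,\Pi\le\Pi .
\]
Every expensive job has $\phi_j=\phi_j\bar v_j(i_j)\,p_j^*\le z(i_j)\,p_j^*$. Consequently,
\[
\sum_{j\text{ expensive}}\phi_j\le\sum_iz(i)\Lambda_i^*\le\|z\|_\gamma\|\Lambda^*\|_q\le\Pi .
\]
The total charge is at most $1+\Pi\le2\Pi$.
\end{proof}

This completes the upper bound of Theorem~\ref{thm:main}.

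\section{Ordered, Single-Crossing, and Heterogeneous Machines}\label{sec:apps}

\paragraph{Ordered machines.}
The non-increasing profiles form a closed model of unrelated type. They satisfy~\eqref{eq:pointwise} with $\pi_i=1/i$, so $W=O(\log m)$. Conversely, let $N=\lfloor\log_2m\rfloor+1$. For $0\le g<N$, take the profile with speed $2^{-g/\gamma}$ on the first $2^g$ machines and zero elsewhere. Each has power $1$, and their join has power $(N+1)/2$. Hence $W=\Theta(\log m)$, and Theorem~\ref{thm:main} gives the ratio $\Theta(\min\{q,\log\log m\})$.

\paragraph{Single-crossing models.}
The closure of such a model can have large width. We therefore cut the model into pieces of small width that share few machines. Assume $m\ge2$. Call machine $i$ \emph{relevant} to $\theta$ if $v_\theta(i)\ge\frac1m\max_{i'}v_\theta(i')$.

\begin{lemma}\label{lem:crossing}
Every single-crossing model has a deterministic $O(\min\{q,\log\log m\})$-competitive algorithm that assigns jobs only to relevant machines.
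\end{lemma}
\begin{proof}
In an optimal schedule, move every job on an irrelevant machine to its fastest machine. The moved jobs now create total load at most $\|\Lambda^*\|_1/m\le\opt$. So some schedule of cost at most $2\,\opt$ uses only relevant machines.

\emph{Blocks.} The set $I_i$ of indices $\theta$ to which $i$ is relevant is an interval, because each condition $v_\theta(i)/v_\theta(i')\ge1/m$ defines a half-line. These intervals cover all indices. Choose a subcover of minimum size, and allot each $\theta$ to one chosen interval $I_g$ that contains it. The indices allotted to $I_g$ form \emph{block} $g$. No $I_i$ meets four chosen intervals, since it could then replace the middle two. So each machine is relevant in at most three blocks.

\emph{The width of a block.} For $\theta$ in block $g$, let $\tilde v_\theta(i)$ be $v_\theta(i)/v_\theta(g)$ rounded down to a power of $2$ if $i$ is relevant to $\theta$, and zero otherwise. For relevant machines this ratio lies in $[1/m,m]$, so only $O(\log m)$ exponents $\ell$ occur.

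Split the machines into two \emph{sides}, according to whether $v_\theta(i)/v_\theta(g)$ is non-decreasing in $\theta$. For a fixed side and exponent $\ell$, the sets
\[
X_{\theta,\ell}=\{i\text{ on that side}:v_\theta(i)\ge2^\ell v_\theta(g)\}
\]
form a chain as $\theta$ varies. List the side so that all these sets are prefixes, and let $r_\ell(i)$ be the position of $i$ in the list. Put $\pi_i=\sum_\ell2/r_\ell(i)$. Then $\sum_i\pi_i=O(\log^2m)$.

We verify~\eqref{eq:pointwise}. Let $v$ be a truncation of $\tilde v_\theta$ with $v(i)=2^\ell$, and let $X=X_{\theta,\ell}$ for the side of $i$. Then $r_\ell(i)\le|X|$. If all machines in $X$ are relevant to $\theta$, then $v\ge2^\ell$ on $X$, so $v(i)^\gamma/P(v)\le1/|X|$. Otherwise $2^\ell v_\theta(g)<\frac1m\max_{i'}v_\theta(i')$. The largest entry of $v$ then exceeds $2^\ell m/2$, so $v(i)^\gamma/P(v)\le2/m\le2/|X|$. In both cases the ratio is at most $\pi_i$. By Lemma~\ref{lem:certificate}, the profiles $\tilde v_\theta$ of the block lie in a closed model of width $O(\log^2m)$.

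\emph{The algorithm.} Run the algorithm of Theorem~\ref{thm:main} separately for each block; it has ratio $c=O(\min\{q,\log\log m\})$. Present a job of size $p$ and index $\theta$ to its block as a job of size $p/v_\theta(g)$ and profile $\tilde v_\theta$. On relevant machines, this overestimates its load by a factor of at most $2$.

Let $\Lambda^g$ be the load created by block $g$, and let $\opt_g$ be the optimum of the instance presented to it. By superadditivity, $(\sum_g\opt_g^q)^{1/q}\le4\,\opt$. Each machine serves at most three blocks, so
\[
\|\Lambda\|_q\le3\Big(\sum_g\|\Lambda^g\|_q^q\Big)^{1/q}\le12c\cdot\opt .
\]
For $q=\infty$, read these expressions as maxima.
\end{proof}

\paragraph{Hierarchies with speeds.}
Give a job that is eligible on machines $1,\dots,\theta$ the profile $v_\theta(i)=s_i\,\varepsilon^{\max\{0,i-\theta\}}$. These profiles are single-crossing, and the change does not increase the optimum. For $0<\varepsilon<\min_is_i/(m\max_is_i)$, every relevant machine is eligible. So Lemma~\ref{lem:crossing} applies.

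\paragraph{Heterogeneous machines.}
Replace each vector job by a scalar job with $p_{ij}=\sum_kp_j(k)/s_i(k)$. This changes the cost of every schedule by a factor between $1$ and $d$. For fixed $d$, the bound $O(\min\{q,\log m\})$ for unrelated machines follows.

For $d=2$, the load $p_{ij}$ is proportional to $(1-\theta)/s_i(1)+\theta/s_i(2)$, where $\theta\in[0,1]$ depends only on the job. A ratio of two positive affine functions of $\theta$ is monotone. Hence the model is single-crossing, and Lemma~\ref{lem:crossing} applies.

\section{Lower Bounds}\label{sec:lower}

Each lower bound gives a distribution over inputs on which the optimum is always small, while every online algorithm has large expected cost. The bounds therefore hold for randomized algorithms.

\subsection{Closed Models}

Let $v_1,\dots,v_W$ witness the width, and let $M=\max_rP(v_r)$. Partition the machines into sets $A_1,\dots,A_W$ by giving machine $i$ to an index $r$ that maximizes $v_r(i)$. Put $a_r=\sum_{i\in A_r}v_r(i)^\gamma$. Then $a_r\le M$ and $\sum_ra_r\ge WM/4$, so at least $W/8$ indices have $a_r\ge M/8$.

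Let $k=\lfloor\min\{q,\log_2(W/8)\}\rfloor$. We may assume $k\ge1$, since otherwise $W<16$ and the bound is trivial. Let $B_k$ consist of $2^k$ indices with $a_r\ge M/8$. For $h=k,k-1,\dots,1$, round $h$ releases tiny jobs of total size $2^{h-1}$, all with the profile
\[
z_h=\bigvee_{r\in B_h}v_r .
\]
After the round, $B_{h-1}$ is chosen as a uniformly random half of $B_h$. Write $B_0=\{r^*\}$.

\begin{lemma}
If the jobs are small enough, then always $\opt\le17M^{-1/\gamma}$.
\end{lemma}
\begin{proof}
From round $h$, give total size $1$ to each set $A_r$ with $r\in B_h\setminus B_{h-1}$. Within $A_r$, machine $i$ receives size $v_r(i)^\gamma/a_r$. Since $z_h\ge v_r$, the loads on $A_r$ have $q$-norm at most $a_r^{-1/\gamma}\le8M^{-1/\gamma}$. Each of the $2^k$ sets is used at most once, so the cost is at most $2^{k/q}\cdot8M^{-1/\gamma}\le16M^{-1/\gamma}$. With small enough jobs, an integral schedule comes arbitrarily close to this.
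\end{proof}

\begin{lemma}
Every online algorithm, even one that splits jobs, has $\E\|\Lambda\|_q\ge\frac k2M^{-1/\gamma}$.
\end{lemma}
\begin{proof}
Let $f_{hi}$ be the size placed on machine $i$ in round $h$. Given everything up to the end of that round, $r^*$ is uniform on $B_h$. So the conditional expectation of $v_{r^*}(i)$ is at least $z_h(i)/2^h$. By H\"older's inequality,
\[
M^{1/\gamma}\,\E\|\Lambda\|_q\ \ge\ \E\sum_iv_{r^*}(i)\Lambda_i
\ =\ \sum_{h=1}^k\E\sum_{i:z_h(i)>0}f_{hi}\frac{v_{r^*}(i)}{z_h(i)}
\ \ge\ \sum_{h=1}^k\frac{2^{h-1}}{2^h}\ =\ \frac k2 .\qedhere
\]
\end{proof}

The ratio is thus at least $k/34$. This completes the proof of Theorem~\ref{thm:main}.

\subsection{Hierarchies and Heterogeneous Machines}

Let $N=2^k$ with $1\le k\le q$. We now take $B_k=\{1,\dots,N\}$, and let $B_{h-1}$ be the left or the right half of the interval $B_h$, each with probability $1/2$. Again $B_0=\{r^*\}$. We write $\algo$ for the cost of the algorithm.

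\paragraph{Hierarchies with speeds.}
Let $R=N^2$. For $g=1,\dots,N$, group $g$ has $R^g$ machines with $\sigma_i=s_i^\gamma=R^{-g}$, so it has power $1$. This uses at most $2N^{2N}$ machines, and we can take $k=\Theta(\min\{q,\log\log m\})$. Any remaining machines form a group $N+1$ with $\sigma_i=R^{-N-1}$.

If $B_h=\{a,\dots,b\}$, round $h$ releases $2^{h-1}R^b$ jobs of size $R^{-b}$, eligible on the groups $g\ge a$. These eligible sets are prefixes of the list of machines from slowest to fastest.

Offline, put $R^{b-g}$ of these jobs on each machine of each group $g\in B_h\setminus B_{h-1}$. The loads of every used group then have $q$-norm $1$, so $\opt\le N^{1/q}\le2$.

Let $V_h$ be the size that the algorithm places on groups $g>b$ in round $h$, and let $V=\sum_hV_h\le N$. Each job placed in this way has $p_j\ge R\sigma_i$. For finite $q$ this gives $p_{ij}^q\ge p_jR^{q-1}$, and for $q=\infty$ it gives $p_{ij}\ge R$. Thus $V\ge1$ implies $\algo\ge R^{1/2}=N\ge V$. In all cases, $V\le1+\algo$.

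Group $r^*$ has power $1$, so by H\"older's inequality $\algo$ is at least the total size placed on it. At the end of round $h$, the index $r^*$ is uniform on $B_h$. Hence
\[
\E[\algo]\ \ge\ \sum_{h=1}^k\frac{2^{h-1}-\E[V_h]}{2^h}\ \ge\ \frac k2-1-\E[\algo],
\]
and the ratio is $\Omega(k)$.

\paragraph{Two dimensions.}
Use the same speeds and sizes in dimension $1$, and enforce eligibility in dimension $2$. In that dimension, group $g$ has speed $K^g$, and the jobs of a round with $B_h=\{a,\dots,b\}$ have size $K^{a-1/2}$. Such a job creates load at most $K^{-1/2}$ if $g\ge a$, and at least $K^{1/2}$ if $g<a$.

For large $K$, dimension $2$ is negligible in schedules that respect the hierarchy, and one violation costs more than any such schedule. So the lower bound carries over. By the reduction in Section~\ref{sec:apps}, it also holds for single-crossing models.

\paragraph{Three dimensions.}
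Take $k=\lfloor\min\{q,\log_2m\}\rfloor$, and give machine $g$ the speeds $(1,K^g,K^{-g})$. If $B_h=\{a,\dots,b\}$, round $h$ releases $2^{h-1}$ jobs of size $(1,K^{a-1/2},K^{-b-1/2})$. For large $K$, the last two dimensions confine these jobs to $B_h$ and are otherwise negligible. Placing one job on each machine of $B_h\setminus B_{h-1}$ shows that $\opt\le2$. The expected load of machine $r^*$ in dimension $1$ is at least $k/2$. Further dimensions can be left empty. This completes the proof of Theorem~\ref{thm:apps}.

\appendix

\section{Splittable Jobs}\label{app:split}

Suppose that both the algorithm and the optimum may split jobs. Then Theorem~\ref{thm:main} holds without closure under truncations. The lower bound never used truncations, so we only need to adapt the algorithms.

For the $O(q)$ bound, cut each job into $2m$ equal pieces and run greedy. The pieces have an integral schedule within a factor $3$ of the optimum: discard the fractions below $1/(2m)$, double the others, and round them up to multiples of $1/(2m)$.

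For models of related type, put $E_\lambda(j)=S_j$. In each stage, let the packer fill the job's machines in $G_t$ up to size $8\sigma_i$ and pass on the rest of the job. The analyses in Sections~\ref{sec:makespan} and~\ref{sec:reduction} still apply. In the latter, both the algorithm and the optimum now place all of $K_\lambda$ on $U_\lambda$.

For models of unrelated type, cut jobs into pieces so small that $p_{ij}\le w_i$ whenever $p_{ij}$ is finite, and drop the term $p_{ij}^q$ from the charge. Then $\Lambda_i\le(H+1)w_i$, and Lemma~\ref{lem:potential} still holds. In Lemma~\ref{lem:nofail}, let $\bar v_j(i)=1/p_{ij}$ for all $i$, and treat all jobs as expensive. We get $\phi_j\le z(i)p_{ij}$ for every eligible $i$. So $\sum_j\phi_j\le\sum_iz(i)\Lambda_i^*\le\Pi$ holds for a fractional optimum as well.

\section{Counterexamples for Models That Are Not Closed}\label{app:examples}

All three examples are for the makespan. The last two use the lower bound of~\cite{ANR}: unit jobs with arbitrary eligible sets can force makespan $\Omega(\log m)$ while $\opt=1$.

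\smallskip\noindent
\emph{Without joins.} The profiles supported on at most one machine have width $4m$, but the ratio is $1$.

\smallskip\noindent
\emph{Without truncations.} Take all positive profiles whose entries are within a factor $\Delta=\log_2m$ of one another. Each has $v(i)\le(\Delta/m)P(v)$, so $W\le4\Delta$. Replacing infinite loads by $\Delta$ in the instance of~\cite{ANR} shows that the ratio is $\Omega(\log m)$, although $\log W=O(\log\log m)$.

\smallskip\noindent
\emph{Of neither type.} List the nonempty machine sets as $S_1,S_2,\dots$, and take zero together with all joins of the profiles $m^t\mathbf{1}_{S_t}$. This model is closed under joins and truncations. A join whose largest index is $t$ has power between $m^t|S_t|$ and $2m^t|S_t|$, so $W\le8$. Yet the model contains every instance with arbitrary eligible sets, and its ratio is $\Omega(\log m)$.

\end{document}
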